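\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\A}{\mathcal A}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\RR}{\mathcal R}
\newcommand{\K}{\mathcal K}
\newcommand{\T}{\mathcal T}
\newcommand{\cs}{\mathsf c}
\newcommand{\vt}{\vartheta}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}

\title[Stability of Riemann solutions of arbitrary amplitude]{Time-asymptotic stability of Riemann solutions of arbitrary amplitude for the compressible Navier--Stokes--Fourier equations}
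\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We remove the smallness of the wave strengths from the stability theorem of Kang, Vasseur and Wang for the one-dimensional Navier--Stokes--Fourier equations. Assume that $1<\gamma\le3$ and $\kappa/(c_v\mu)\le\min\{2\gamma-1,3\}$, a range which contains the standard values for air and for monatomic gases. Then the viscous wave pattern of every Riemann solution without vacuum, started once its waves have separated, is time-asymptotically stable under small $H^1$ perturbations, up to shifts of the shocks. The shocks, the contact wave and the rarefactions may all be arbitrarily strong. The proof has two parts. For all values of the parameters, we show that the stability estimate for the pattern holds if and only if its viscous shocks are spectrally stable. In the above range, we show by an energy estimate that viscous shocks of every strength are spectrally stable.
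\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In Lagrangian coordinates, the specific volume $v>0$, the velocity $u$ and the temperature $\theta>0$ of a viscous, heat-conducting ideal gas on the line satisfy
\begin{equation}\label{NS}
\begin{cases}
v_t-u_x=0,\\
u_t+p_x=(\mu u_x/v)_x,\\
c_v\theta_t+pu_x=\HH:=(\kappa\theta_x/v)_x+\mu u_x^2/v,
\end{cases}
\qquad p=\frac{R\theta}{v},\quad c_v=\frac{R}{\gamma-1},
\end{equation}
with constants $R,\mu,\kappa>0$ and $\gamma>1$. We write $U=(v,u,\theta)$, abbreviate \eqref{NS} as $U_t=\mathcal N(U)$, and denote by $\cs=\sqrt{\gamma p/v}$ the sound speed. A solution with limits $U_\pm$ at $x=\pm\infty$ is expected to approach a viscous version of the solution of the Euler equations ($\mu=\kappa=0$) with Riemann data $U_\pm$.

For weak waves this is well understood. We refer to \cite{MN85,KM,Goodman,HM,LZ} for shocks, to \cite{MN86,NYZ} for rarefactions, and to \cite{HXY,HLM} for contact waves. Kang, Vasseur and Wang \cite{KVW} used the method of $a$-contraction with shifts to prove the $H^1$ stability of the generic pattern, made of a rarefaction, a contact wave and a shock, when all three are weak. Their result has since been extended to two weak shocks and a weak contact wave \cite{HL}, and complemented by decay rates \cite{Chen}. Huang, Kang, Lee and Oh \cite{HKLO}, for the inflow problem, and Han and Kim \cite{HK}, for a capillary fluid, allow a strong rarefaction, but they keep the contact wave and the shock weak. A single strong contact discontinuity is studied in the preprint \cite{Zheng}.

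Less is known about strong shocks. Mascia and Zumbrun \cite{MZ} showed that a single spectrally stable shock is nonlinearly stable under small, smooth, integrable perturbations. For barotropic gases, shocks of every strength can be treated by energy estimates \cite{VY,HH}. For \eqref{NS}, spectral stability was proved for weak shocks in \cite{HZ}, and recently for sufficiently strong shocks by Humpherys \cite{Hum}. For the whole range of strengths at physical parameter values we know only of the numerical study of Humpherys, Lyng and Zumbrun \cite{HLZ}.

In this paper none of the three waves is assumed to be weak.

\medskip\noindent{\bf The inviscid Riemann solution:} We assume only that it contains no vacuum. It then consists of a $1$-wave from $U_-$ to a state $U_*$, a contact discontinuity from $U_*$ to a state $U^*$, with $u_*=u^*$ and $p_*=p^*$, and a $3$-wave from $U^*$ to $U_+$. Each outer wave is a rarefaction or a Lax shock, and any of the waves may be absent. A $3$-shock has a speed $\sigma_3$ with
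\begin{equation}\label{Lax}
\cs(U_+)<\sigma_3<\cs(U^*).
\end{equation}
We call $U_+$ its upstream state and $U^*$ its downstream state. The reflection $(x,u)\mapsto(-x,-u)$ exchanges $1$-waves and $3$-waves.

\medskip\noindent{\bf The viscous ansatz:} Let $i\in\{1,3\}$. If the $i$-wave is a rarefaction, let $U^i$ be its smooth approximation from Section~\ref{s:rar}. If it is absent, let $U^i$ be the corresponding constant state. If it is a shock with viscous profile $S_i$, let
\[
U^i=S_i(\xi_i),\qquad \xi_i=x-\sigma_it-X_i(t),
\]
where $X_i$ is a shift. The viscous contact wave $U^C$ of \cite{HXY} is given by
\begin{equation}\label{contact}
\theta^C_t=\frac{(\gamma-1)\kappa p_*}{\gamma R^2}(\ln\theta^C)_{xx},\qquad v^C=\frac{R\theta^C}{p_*},\qquad u^C=u_*+\frac{(\gamma-1)\kappa}{\gamma R}(\ln\theta^C)_x,
\end{equation}
where $\theta^C$ is a function of $x/\sqrt t$ with limits $\theta_*$ and $\theta^*$. We set
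\[
\bar U=\bar U^X:=U^1+U^C+U^3-U_*-U^*,
\]
and write $\bar U^0$ when the shifts are zero. A shock profile $S$ with speed $\sigma$ is \emph{spectrally stable} if the linearized operator $\LL=\sigma\partial_\xi+\mathcal N'(S)$ on $L^2(\R;\mathbb C^3)$, with domain $H^1\times H^2\times H^2$, has no eigenvalue $\lambda\ne0$ with $\re\lambda\ge0$.

\begin{theorem}\label{T1}
Assume that
\begin{equation}\label{range}
1<\gamma\le3,\qquad \nu:=\frac{\kappa}{c_v\mu}\le\min\{2\gamma-1,3\}.
\end{equation}
Let $U_\pm$ be any two states whose Riemann solution contains no vacuum. Then there are $T_*,\varepsilon_0,C_0>0$ with the following property. If $T_0\ge T_*$ and
\[
\|U_0-\bar U^0(T_0,\cdot)\|_{H^1(\R)}\le\varepsilon_0,
\]
then \eqref{NS} has a unique global solution with $U(T_0)=U_0$. There are $C^1$ shifts $X_i$, one for each shock, with $X_i(T_0)=0$, such that $w=(\phi,\psi,\vt):=U-\bar U^X$ belongs to $C([T_0,\infty);H^1)$ and
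\begin{equation}\label{main}
\sup_{t\ge T_0}\|w\|_{H^1}^2+\int_{T_0}^\infty\Big(\|w_x\|_{L^2}^2+\|(\psi,\vt)_{xx}\|_{L^2}^2+\sum_i|\dot X_i|^2\Big)dt\le C_0\big(\|w(T_0)\|_{H^1}^2+T_0^{-1/2}\big).
\end{equation}
Moreover,
\begin{equation}\label{conv}
\sup_{x\in\R}|U(t,x)-\bar U^X(t,x)|+\sum_i|\dot X_i(t)|\to0\qquad\text{as }t\to\infty.
\end{equation}
In \eqref{conv} the smooth rarefactions may be replaced by the self-similar inviscid ones.
\end{theorem}

This is the combination of the next two results.

\begin{theorem}\label{T2}
Let $\gamma>1$ and $R,\mu,\kappa>0$ be arbitrary, and fix a Riemann solution without vacuum. The conclusion of Theorem~\ref{T1} holds if and only if each of its viscous shocks is spectrally stable.
\end{theorem}

\begin{theorem}\label{T3}
Under \eqref{range}, every viscous shock of \eqref{NS} is spectrally stable.
\end{theorem}

\begin{remark}
If $\mu$ is $4/3$ times the shear viscosity and $\mathrm{Pr}$ is the Prandtl number, then $\nu=3\gamma/(4\,\mathrm{Pr})$. A monatomic gas has $(\gamma,\nu)=(5/3,15/8)$, and air has $\gamma=7/5$ and $\nu\approx3/2$. Both satisfy \eqref{range}. A bulk viscosity only lowers $\nu$.
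\end{remark}

\begin{remark}
Outside \eqref{range}, Theorem~\ref{T2} still applies to every Riemann solution without shocks. By \cite{HZ} it also applies to weak shocks combined with a contact wave and a rarefaction of any strength. We do not know whether Theorem~\ref{T3} holds for all $\gamma$ and $\nu$.
\end{remark}

\begin{remark}
The data in \cite{KVW} are close to the Riemann data in $L^2$ and have a small derivative in $L^2$. Such data exist only if $|U_+-U_-|$ is small. Here the data are close to the pattern at a large time $T_0$, which plays the role of the large width of the smooth rarefaction in \cite{HKLO}. Our constants depend on the Riemann solution. Unlike those of \cite{KVW}, they are not shown to be uniform as the wave strengths tend to zero. As in \cite{KVW}, the perturbation need not be integrable.
\end{remark}

\noindent{\bf The method:} We keep the relative entropy \cite{Daf,DiP} and, as in \cite{KVW}, shifts driven by a localized average of the perturbation. The $a$-contraction estimate, which uses the weakness of the shock, is replaced by three arguments.

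First, spectral stability forces the perturbation near a shock to stay close to a finite-dimensional space of stationary solutions of the linearized equation. This step resembles the theorem of Katznelson and Tzafriri \cite{KT}. Seen from far away, the viscous shock then obeys the linearized Rankine--Hugoniot conditions.

Second, away from the shocks, the acoustic part and the entropy part of the perturbation satisfy separate energy inequalities. A shock of any strength absorbs acoustic energy, so repeated reflections between strong waves cause no growth. For inviscid patterns, conditions on such reflections appear in \cite{Sch,Lew}. The viscous coupling of the two parts is removed by a cross term of Kawashima's type \cite{Kaw}.

Third, at the contact wave we control the acoustic part by a variant of the heat kernel weight of \cite{HLM}. The entropy part is weighted by the reciprocal of a positive supersolution of the linearized diffusion equation, as in the general relative entropy method \cite{MMP}. The supersolution comes from scaling, as in \cite{BC}.

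Theorem~\ref{T3} starts from the weighted estimate for antiderivatives in \cite{MN85,KM}. We add a change of unknowns after which the temperature equation no longer contains the perturbation of $v$, and a weight which makes the resulting quadratic form pointwise positive.

\medskip
Section~\ref{S2} describes the three waves. Section~\ref{S3} reduces the sufficiency part of Theorem~\ref{T2} to an a priori estimate, which is proved in Sections~\ref{S4}--\ref{S6}. Necessity is shown in Section~\ref{s:nec}. Section~\ref{S7} proves Theorem~\ref{T3} and can be read directly after Section~\ref{S2}. The appendices contain the energy identities, a resolvent bound and an elementary inequality.

\section{Preliminaries}\label{S2}

The constants $C,c>0$ depend only on the gas and on the Riemann solution. We write $\|\cdot\|$ for the norm of $L^2(\R)$, and $\jp\xi=(1+\xi^2)^{1/2}$. We also use
\[
\alpha=\frac{\gamma-1}{\gamma},\qquad z=p^{1/\gamma}v=R\theta p^{-\alpha},\qquad a(p)=\frac{\alpha\kappa}{R}\,p^{1/\gamma}.
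\]
The variable $z$ is a function of the physical entropy.

\subsection{Approximate rarefaction wave}\label{s:rar}
Let the fan have edge speeds $\lambda_l<\lambda_r$. Solve $\Lambda_t+\Lambda\Lambda_x=0$ with $2\Lambda(0,x)=\lambda_r+\lambda_l+(\lambda_r-\lambda_l)\tanh x$, and let $U^R(t,x)$ be the point of the rarefaction curve with characteristic speed $\Lambda(t,x)$. This is a smooth solution of the Euler equations, and $z$ is constant on it. The following facts hold for any strength.

\begin{lemma}[\cite{MN86}; see {\cite[Lemma 2.1]{KVW}}]\label{L:rar}
For $t\ge1$,
\[
|U^R_t|+|U^R_x|+|U^R_{xx}|\le Cu^R_x\le C/t,\qquad \|U^R_{xx}\|_{L^1}\le C/t.
\]
Outside $[\lambda_lt,\lambda_rt]$, the difference between $U^R$ and the adjacent end state, and its derivatives, decay exponentially in the distance to this interval. As $t\to\infty$, the difference between $U^R$ and the self-similar fan tends to zero uniformly.
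\end{lemma}

\subsection{Viscous contact wave}
The self-similar solution in \eqref{contact} exists for all $\theta_*,\theta^*>0$ \cite{DP}. On it $z=Z(y)$, where $y=x/\sqrt t$ and
\begin{equation}\label{Zode}
-\tfrac y2Z'=a_*(\ln Z)'',\qquad a_*=a(p_*).
\end{equation}
Thus $(Z'/Z)'=-\frac{yZ}{2a_*}(Z'/Z)$. If $\theta_*\ne\theta^*$, it follows that $Z'$ has no zero and that all derivatives of $Z$ have Gaussian decay.

\begin{lemma}\label{L:N}
The function $N=Z+\frac y2Z'+|Z'|$ satisfies $c\le N\le C$. As a function of $(t,x)$ it satisfies
\[
N_t-a_*(N/Z)_{xx}=\frac{|Z'|}{2t}.
\]
\end{lemma}

\begin{proof}
We may assume $\theta_*\ne\theta^*$. Put $\mathcal PF=-\frac y2F'-a_*(F/Z)''$ and $N_0=Z+\frac y2Z'$. Since $kZ(\sqrt k\,y)$ solves \eqref{Zode} for all $k>0$, we have $\mathcal PN_0=0$. Differentiating \eqref{Zode} gives $\mathcal P|Z'|=\frac12|Z'|$. This proves the equation.

The limits of $N_0$ at $\pm\infty$ are positive. If $N_0$ were negative somewhere, then for some $k>0$ the function $F=N_0+k|Z'|$ would be nonnegative and have a zero. There $\mathcal PF\le0$, whereas $\mathcal PF=\frac k2|Z'|>0$. So $N_0\ge0$, and $N$ is positive with positive limits.
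\end{proof}

\subsection{Viscous shock wave}\label{s:shock}
It suffices to consider a $3$-shock, with speed $\sigma$. Gilbarg \cite{Gil} proved that, whatever its strength, it has a profile, unique up to translation, along which $v'>0$ and $\theta'<0$.

Let $p_0=p_++\sigma^2v_+$, and measure $t,x,v,u,R\theta$ in the units $\mu/p_0$, $\mu\sigma/p_0$, $p_0/\sigma^2$, $p_0/\sigma$, $p_0^2/\sigma^2$. In these \emph{normalized variables} $\sigma=\mu=R=p_0=1$, and only $\nu$ and $\Gamma:=\gamma-1$ remain. After adding a constant to $u$, the profile is $S=(V,-V,\Theta)$, where
\begin{equation}\label{prof}
V'=\Pi V-\Theta,\qquad \nu\Theta'=-Vq,\qquad \Pi:=1-V,\qquad q:=\Theta-\tfrac\Gamma2\Pi^2-\Theta_0 .
\end{equation}
Here $q>0$, and $\Pi$ equals the pressure at both ends, so that $V$, $\Pi$ and $\Theta$ are bounded away from zero. By \eqref{Lax}, $V>\gamma\Pi$ at $+\infty$ and $V<\gamma\Pi$ at $-\infty$. Evaluating the constant $\Theta_0$ at $+\infty$ gives $\Theta_0=\Pi(V-\Gamma\Pi/2)>0$. At the end states, the Jacobian of the planar system \eqref{prof} has determinant $V(V-\gamma\Pi)/\nu$ and trace $\Pi-V-V/\nu$. Hence the downstream state is a saddle, the upstream state is a sink, and $S$ converges exponentially with all its derivatives. Differentiating \eqref{prof},
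\begin{equation}\label{prof2}
V''=(\Pi-V)V'-\Theta',\qquad q'=\Theta'+\Gamma\Pi V'.
\end{equation}

With $D=\lambda-\partial_\xi$, the equation $(\lambda-\LL)(\phi,\psi,\vt)=f$ reads
\begin{equation}\label{lin}
\begin{gathered}
D\phi-\psi'=f_1,\qquad D\psi-\tau'=f_2,\qquad D\vt+\Gamma(\Pi\psi'+V'\tau)-j'=f_3,\\
\tau=\frac{\psi'-\vt+\Pi\phi}{V},\qquad j=\frac{\nu\vt'+q\phi}{V}.
\end{gathered}
\end{equation}
The conservative form of the third equation is
\begin{equation}\label{lin3}
D(\vt-\Gamma V\psi)-(j-\Gamma V\tau-\Gamma\Pi\psi)'=f_3-\Gamma Vf_2.
\end{equation}
Note that $\LL S'=0$. The next lemma is proved in Appendix~\ref{AppB}.

\begin{lemma}\label{L:res}
Eigenfunctions of $\LL$ with $\re\lambda\ge0$, $\lambda\ne0$, are smooth and decay exponentially with their derivatives. If $S$ is spectrally stable, there is an integer $k\ge1$ such that
\[
\|(\lambda-\LL)^{-1}\|_{L^2\to L^2}\le C(1+|\lambda|^{-k})\qquad\text{for }\re\lambda\ge0,\ \lambda\ne0.
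\]
\end{lemma}

\subsection{Hardy inequality and cutoffs}
Hardy's inequality for $f-f(0)$ shows that, for every positive continuous function $g$,
\begin{equation}\label{Hardy}
\int_\R\jp\xi^{-2}|f|^2\,d\xi\le C_g\int_\R\big(|f'|^2+g|f|^2\big)d\xi .
\end{equation}
Fix a smooth nondecreasing $\chi_0$ which is $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. For $0<\delta<1$ let $\chi_\delta(\xi)=\chi_0(\delta\ln\xi)$ if $\xi>0$, and $\chi_\delta(\xi)=0$ otherwise. Then
\begin{equation}\label{chi}
\operatorname{supp}\chi_\delta'\subset[2/\delta,e^{2/\delta}],\qquad \int\chi_\delta'=1,\qquad |\chi_\delta'|+|\chi_\delta''|\le C\delta\jp\xi^{-1}.
\end{equation}

\section{Proof of Theorem \ref{T2}}\label{S3}

Except in Sections~\ref{s:nec} and \ref{S7}, the shocks are from now on assumed to be spectrally stable.

\subsection{Local in time solutions}
We use the classical local theory, in the form stated in \cite[Proposition 3.1]{KVW}.

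\begin{proposition}\label{P:loc}
Let $\underline U$ be smooth, monotone in each component, and equal to $U_\pm$ for $\pm x\ge1$. If $\|U_0-\underline U\|_{H^1}\le M$ and $v_0,\theta_0\ge1/M$, then \eqref{NS} has a unique solution on a time interval whose length depends only on $M$. On this interval $U-\underline U\in C_tH^1$, $(u,\theta)_{xx}\in L^2_tL^2$, and $v,\theta$ are bounded away from zero.
\end{proposition}

\subsection{Construction of the shifts}
For each shock choose $\ell_i\in C_c^\infty((-1,1);\R^3)$ with $\int\ell_i\cdot S_i'=1$, and let
\begin{equation}\label{shift}
\dot X_i(t)=-\int_\R\ell_i(\xi_i)\cdot(U-\bar U^X)(t,x)\,dx,\qquad X_i(T_0)=0.
\end{equation}
On a compact interval of existence of $U$, the right side is bounded, continuous in $t$ and Lipschitz in $X$. So the shifts exist there and are $C^1$.

\subsection{A priori estimates}
Fix $c_0>0$ smaller than the exponential decay rates of the shock profiles and the Gaussian decay rate of $Z'$. Put
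\[
\omega_S=\sum_{\rm shocks}e^{-c_0|\xi_i|},\qquad \omega_C=t^{-1}e^{-c_0x^2/t},\qquad \omega_R=\sum_{\rm rarefactions}u^i_x,
\]
with $\omega_C=0$ if there is no contact wave. We write $\iint$ for the integral over $[T_0,T]\times\R$ and define
\begin{gather*}
\G^S=\iint\omega_S|w|^2,\qquad \G^C=\iint\omega_C|w|^2,\qquad \E=\|w(T_0)\|_{H^1}^2+T_0^{-1/2},\\
\M=\sup_{[T_0,T]}\|w\|_{H^1}^2+\iint\big(|w_x|^2+|(\psi,\vt)_{xx}|^2\big)+\G^S+\G^C.
\end{gather*}
By \eqref{shift},
\begin{equation}\label{Xdot}
|\dot X_i|\le C\|w\|_{L^\infty},\qquad \int_{T_0}^T|\dot X_i|^2dt\le C\G^S.
\end{equation}

\begin{proposition}\label{P:main}
There are $\varepsilon_1,C_1>0$, independent of $T_0$ and $T$, such that every solution on $[T_0,T]$ in the class of Proposition~\ref{P:loc} with $\M+T_0^{-1}\le\varepsilon_1$ satisfies $\M\le C_1\E$.
\end{proposition}

\subsection{Conclusion}
The quantity $\M$ is continuous in $T$ and equals $\|w(T_0)\|_{H^1}^2$ at $T=T_0$. If $\varepsilon_0$ and $T_*^{-1}$ are small, the two propositions therefore give a global solution with $\M\le C_1\E$ for all $T$. With \eqref{Xdot}, this is \eqref{main}. Equations \eqref{pert} below then show that $\psi_t$, $\vt_t$ and $\phi_{xt}$ lie in $L^2((T_0,\infty)\times\R)$. Hence both $\|w_x\|^2$ and its time derivative are integrable, and $\|w_x\|\to0$. Now \eqref{conv} follows from $\|w\|_{L^\infty}^2\le2\|w\|\|w_x\|$ and \eqref{Xdot}. The last assertion of Theorem~\ref{T1} follows from Lemma~\ref{L:rar}. Thus sufficiency reduces to Proposition~\ref{P:main}.

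\medskip\noindent$\bullet$ {\bf Notation.} We denote by $\RR$ any quantity with the following property: for every $\epsilon>0$ there is $C_\epsilon$ such that
\[
|\RR|\le\epsilon\M+C_\epsilon\E\qquad\text{whenever }\M+T_0^{-1}\le1/C_\epsilon .
\]
A small parameter $\delta$ will appear below. The constants $C_\epsilon$, and the required smallness of $\M+T_0^{-1}$, may depend on $\delta$. The constants $C$ and $c$ do not.

\section{Relative entropy estimates}\label{S4}

\subsection{Wave interaction estimates}
Choose $c_1>0$ such that the outer inviscid waves lie in $|x|\ge8c_1t$. By \eqref{Xdot} we may assume $|X_i|\le c_1t$. In the zones
\begin{equation}\label{zones}
x\le-4c_1t,\qquad |x|\le4c_1t,\qquad x\ge4c_1t,
\end{equation}
the ansatz equals $U^1$, $U^C$, $U^3$ respectively, up to an error which is $O(e^{-c(t+|x|)})$ with its derivatives. The contact wave solves the first equation of \eqref{NS} exactly, and the other two up to $O(t^{-3/2}e^{-c_0x^2/t})$. By Lemma~\ref{L:rar} we obtain
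\[
\bar U_t=\mathcal N(\bar U)-r,\qquad r=\sum_i\dot X_iS_i'(\xi_i)+Q,\qquad Q_1=0,
\]
and there is a function $\varpi\ge|Q|$ with $\|\varpi\|_{L^1}+\|\varpi\|\le C/t$ such that
\begin{equation}\label{bounds}
\begin{gathered}
|\bar U_x|\le C(\omega_S+\omega_C^{1/2}+t^{-1}),\qquad |\bar U_t|+|\bar u_x|+|\bar p_x|+|\bar U_{xx}|\le C(\omega_S+t^{-1}),\\
\bar u_x=\omega_R+O(\omega_S+\omega_C),\qquad |\bar\HH|+|\bar U_{xx}|+|\bar U_x|^2\le C(\omega_S+\omega_C+\varpi).
\end{gathered}
\end{equation}
A bar means evaluation on $\bar U$. By the Sobolev and H\"older inequalities,
\begin{equation}\label{negl}
\begin{gathered}
\iint\big(|w||w_x|^2+|w_x|^2|(\psi,\vt)_x|^2+|w|^2|(\psi,\vt)_{xx}|^2+t^{-1/2}|w|^2|w_x|\big)\le C\M^{3/2},\\
\iint\big(t^{-1/2}|w_x|^2+t^{-3/2}|w|^2+\varpi|w|+\varpi^2\big)\le C\big(T_0^{-1/2}\M+T_0^{-1/4}\M^{1/2}+T_0^{-1}\big).
\end{gathered}
\end{equation}
Here we used $\int|w|^2|w_x|\,dx\le C\|w\|^{3/2}\|w_x\|^{3/2}$ and $\int\varpi|w|\,dx\le Ct^{-1}\|w\|^{1/2}\|w_x\|^{1/2}$. All integrals in \eqref{negl} are therefore of type $\RR$.

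\subsection{Energy identities}
Let $\pi=p-\bar p$ and $s=(z-\bar z)/\bar z$. Then $|w|$ is comparable to $|(\psi,\pi,s)|$, and
\begin{equation}\label{pert}
\phi_t-\psi_x=r_1,\qquad \psi_t+\pi_x=I_x+r_2,\qquad c_v\vt_t+\bar p\psi_x+\pi u_x=J_x+J_0+c_vr_3,
\end{equation}
where
\begin{align*}
I&=\mu(u_x/v-\bar u_x/\bar v)=\mu\psi_x/v+O(|\bar u_x||w|),\\
J&=\kappa(\theta_x/v-\bar\theta_x/\bar v)=\kappa\vt_x/v+O(|\bar U_x||w|),\\
J_0&=\mu(u_x^2/v-\bar u_x^2/\bar v)=O(\psi_x^2+|\bar u_x\psi_x|+\bar u_x^2|w|).
\end{align*}
From $p_t+\cs^2u_x=(\gamma-1)\HH/v$, $z_t=\alpha p^{-\alpha}\HH$ and $R\theta_x/v=p(\ln z)_x+\alpha p_x$ we also get
\begin{align}
\pi_t+\bar\cs^2\psi_x&=\frac{\gamma-1}{v}(J_x+J_0)+O\big(|w||\psi_x|+(|\bar u_x|+|\bar\HH|)|w|+|r|\big),\label{pi}\\
(\bar zs)_t&=\alpha p^{-\alpha}(J_x+J_0)+O(|\bar\HH||\pi|+|r|),\label{s}\\
J&=\frac\kappa R(\bar ps_x+\alpha\pi_x)+O(|w||s_x|+|\bar U_x||\pi|).\label{J}
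\end{align}
With $\Phi(y)=y-1-\ln y$, the relative entropy and its acoustic part are
\[
\eta=\frac{\psi^2}2+R\bar\theta\,\Phi\Big(\frac v{\bar v}\Big)+c_v\bar\theta\,\Phi\Big(\frac\theta{\bar\theta}\Big),\qquad \A=\frac{\psi^2}2+c_v\theta+\bar pv-\frac{\bar p^\alpha z}{\alpha}.
\]
The second quantity is the classical available energy, relative to the state with pressure $\bar p$ and the same entropy as $U$. In Appendix~\ref{AppA} we check that
\begin{equation}\label{Aquad}
\A=\tfrac12(\psi^2+\pi^2/\bar\cs^2)+O(\pi^2|w|)
\end{equation}
and
\begin{align}
\eta_t+(\psi\pi)_x&=\psi I_x+\frac\vt\theta(J_x+J_0)-\bar p\bar u_x\Big[\Phi\Big(\frac p{\bar p}\Big)+\gamma\Phi\Big(\frac v{\bar v}\Big)\Big]+O(|\bar\HH||w|^2+|r||w|),\label{eta}\\
\A_t+(\psi\pi)_x&=\psi I_x+H(J_x+J_0)+\bar u_xB+O(|\bar\HH||\pi||w|+|r||w|),\label{ac}
\end{align}
where $H=1-(\bar p/p)^\alpha$, $|B|\le C|\pi||w|$ and $B\le Cs^2$.

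\subsection{Reduction to the localized terms}

\begin{lemma}\label{L:basic}
We have $\M\le C(\E+\G^S+\G^C)$. Moreover $\|w(t)\|^2\le C\E$ for $t\le T_0+1$.
\end{lemma}

\begin{proof}
Let $\G=\G^S+\G^C$. By \eqref{Xdot}, \eqref{bounds} and \eqref{negl}, the integrals of $|r||w|$, $|r|^2$, $|r_{1x}|^2$ and $(|\bar U_{xx}|+|\bar U_x|^2)|w|^2$ are at most $C\G+\RR$. Integrate \eqref{eta}, integrating $I_x$ and $J_x$ by parts. Since $\omega_R\ge0$,
\[
\sup\|w\|^2+\iint|(\psi,\vt)_x|^2\le C\G+\RR .
\]
Following Kanel' \cite{Kanel}, let $\zeta=\mu(\ln(v/\bar v))_x=\mu\phi_x/v+O(|\bar U_x||w|)$. Then $\zeta_t=(I+\mu r_1/\bar v)_x$, so
\[
\frac d{dt}\int\Big(\frac{\zeta^2}2-\psi\zeta\Big)=\int\zeta\big(\pi_x-r_2+\mu(r_1/\bar v)_x\big)+\int\psi_x(I+\mu r_1/\bar v).
\]
As $\pi_x=-p\zeta/\mu+O(|\vt_x|+|\bar U_x||w|)$, this gives $\sup\|\phi_x\|^2+\iint\phi_x^2\le C\G+\RR$. Finally, $\psi_t-\mu\psi_{xx}/v$ and $c_v\vt_t-\kappa\vt_{xx}/v$ are
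\[
O\big(|w_x|+|w_x||(\psi,\vt)_x|+(|\bar U_x|+|\bar U_{xx}|)|w|+|r|\big).
\]
Multiplying them by $-\psi_{xx}$ and $-\vt_{xx}$ bounds the rest of $\M$ by $C\G+\RR$. This proves the first claim. With $t$ in place of $T$, it gives $\|w(t)\|^2\le C\E+C\int_{T_0}^t\|w\|^2$, and the second claim follows from Gronwall's lemma.
\end{proof}

\subsection{The acoustic part at the contact wave}

\begin{lemma}\label{L:mor}
$\iint\omega_C(\psi^2+\pi^2)=\RR$.
\end{lemma}

\begin{proof}
Assume that there is a contact wave. Let $g_0\ge0$ be a cutoff supported in $[-4c_1,4c_1]$ and equal to $1$ near $0$, and put
\[
g=t^{-1/2}g_0(x/t)\exp\Big(K\int_{-\infty}^{x/\sqrt t}e^{-c_0y^2}dy\Big).
\]
On its support $|\bar U_x|\le Ct^{1/2}\omega_C+Ce^{-ct}$ and $|\bar U_t|+|\bar u_x|+|\bar\HH|\le C/t$. Also $g_x=Kt^{1/2}\omega_Cg+O(t^{-3/2})$. For a large fixed $K$, both $g_x$ and $(g/\bar\cs^2)_x$ are therefore at least $c\,\omega_C-Ct^{-3/2}$. By \eqref{pert} and \eqref{pi}, after integrating $I_x$ and $J_x$ by parts,
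\begin{align*}
\frac d{dt}\int\frac g{\bar\cs^2}\psi\pi={}&\frac12\int\big(g_x\psi^2+(g/\bar\cs^2)_x\pi^2\big)\\
&+O\Big(\int t^{-1/2}\big(|w_x|^2+|w|^2|w_x|+|r||w|\big)+t^{-3/2}|w|^2\Big).
\end{align*}
Integrate in time and use \eqref{Xdot} and \eqref{negl}. The boundary terms are $O(T_0^{-1/2}\M)$.
\end{proof}

\subsection{Decoupling away from the shocks}
Let
\[
\Omega=\{(t,x):|\xi_i|\ge2/\delta\text{ for each shock}\},\qquad \rho=t^{-1}+\delta\sum_i\jp{\xi_i}^{-1}.
\]
By \eqref{Hardy}, $\iint\rho^2|w|^2\le C\delta^2\M+\RR$. Where all $|\xi_i|\ge1/\delta$ we have $\omega_S\le C\delta^2\sum_i\jp{\xi_i}^{-2}\le C\rho^2$. We write
\[
F\preceq G\quad\text{if}\quad F\le G+C\delta^{1/2}\M+\RR,
\]
and $F\approx G$ if $F\preceq G\preceq F$. A function $f$ is \emph{controlled} if $\iint_\Omega|f|^2\le C\M+\RR$, and \emph{small} if $\iint_\Omega|f|^2\le C\delta\M+\RR$. If $f$ is controlled and $g$ is small, then $|w|f$ is small and $\iint_\Omega|fg|\approx0$. By \eqref{Xdot}, \eqref{bounds}, \eqref{negl} and Lemma~\ref{L:mor},
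\begin{equation}\label{list}
\begin{aligned}
&w_x,\ \ \omega_C^{1/2}w,\ \ \pi_x,\ \ s_x,\ \ I,\ \ J&&\text{are controlled},\\
&\rho w,\ \ \omega_C^{1/2}(\psi,\pi),\ \ |\bar U_x||w_x|,\ \ |w_x||(\psi,\vt)_x|,\ \ J_0,\ \ r,\ \ r_{1x}&&\text{are small}.
\end{aligned}
\end{equation}
This remains true with $1/\delta$ in place of $2/\delta$ in the definition of $\Omega$. The same bounds give
\begin{equation}\label{errs}
\iint_\Omega\big(|r|+|J_0|+(|\bar\HH|+\omega_S+\omega_C)|\pi|\big)|w|\approx0 .
\end{equation}

\begin{lemma}\label{L:second}
The functions $\psi_{xx}$, $\vt_{xx}$, $\psi_t+\pi_x$ and $s_t$ are small. On each time slice $\Omega_t$ of $\Omega$ we have $\int_{\Omega_t}|w_x|^2\le C\delta\M+\RR$.
\end{lemma}

\begin{proof}
Take a cutoff $0\le n\le1$ which equals $1$ on $\Omega$, vanishes if some $|\xi_i|\le1/\delta$, and satisfies $|n_t|+|n_x|\le C\delta$. Since $\pi=(R\vt-\bar p\phi)/v$, we may write \eqref{pert} as
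\[
\psi_t=-\Big(\frac{R\vt-\bar p\phi}{\bar v}\Big)_x+\frac\mu v\psi_{xx}+g_2,\qquad c_v\vt_t=-\bar p\psi_x+\frac\kappa v\vt_{xx}+g_3,
\]
where $\iint n^2|(g_2,g_3)|^2\le C\delta\M+\RR$ by \eqref{list}. Differentiate
\[
\frac12\int n^2\Big(\frac{\bar p}{\bar v}\phi_x^2+\psi_x^2+\frac{c_v}{\bar\theta}\vt_x^2\Big)dx
\]
in time. The diffusion gives $-\int n^2v^{-1}(\mu\psi_{xx}^2+\kappa\vt_{xx}^2/\bar\theta)$. Because $\bar p/\bar\theta=R/\bar v$, the hyperbolic terms which contain second derivatives add up to
\[
\int n^2\Big[\frac R{\bar v}(\psi_x\vt_x)_x+\psi_{xx}\Big(\vt\Big(\frac R{\bar v}\Big)_x-\phi\Big(\frac{\bar p}{\bar v}\Big)_x\Big)\Big].
\]
Integrate this expression by parts once, and apply Young's inequality to the remaining terms. Up to half of the diffusion, everything is then bounded by
\[
C\int\Big((\delta+t^{-1/2})\big(|w_x|^2+|\bar U_x|^2|w|^2\big)+\rho|w||w_x|+n^2|(g_2,g_3)|^2+n^2|r_{1x}||w_x|\Big).
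\]
The time integral of this is at most $C\delta\M+\RR$, since $\|nr_{1x}\|\le C\delta^2\sum|\dot X_i|$. This proves the claims on $\psi_{xx}$, $\vt_{xx}$ and $w_x$. Hence $I_x$ and $J_x$ are small, and the other claims follow from \eqref{pert} and \eqref{s}.
\end{proof}

Call a $C^1$ weight $m$ \emph{admissible} if
\[
|m|\le C,\qquad |m_t|\le C\rho,\qquad |m_x|\le C(\rho+\omega_C^{1/2})\qquad\text{on }\Omega.
\]
Smooth functions of $\bar U$ are admissible, and so are products of admissible weights.

\begin{lemma}\label{L:bal}
Let $m\ge0$ be admissible and vanish outside $\Omega$. Then
\begin{gather}
-\iint(m_t\A+m_x\psi\pi)\preceq C\iint\omega_Rs^2,\label{balA}\\
\iint\Big(-\frac12m_t\bar z^2s^2+a(\bar p)(m\bar zs)_xs_x\Big)\preceq0.\label{balS}
\end{gather}
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{cross}
\iint n_1\pi_x(n_2s)_x\approx0
\end{equation}
if $n_1,n_2$ are admissible and one of them vanishes outside $\Omega$. Let $f=n_2s$. Then $f_x$ is controlled, while $f_t$ and $\psi_t+\pi_x$ are small. Hence
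\[
\iint n_1\pi_xf_x\approx-\iint n_1\psi_tf_x=\Big[\int(n_1\psi)_xf\Big]_{T_0}^T+\iint n_{1t}\psi f_x-\iint(n_1\psi)_xf_t .
\]
Each of the last two integrands is the product of a small and a controlled function. The boundary term is at most $C\sup_t\big(\|\psi_x\|_{L^2(\Omega_t)}+(\delta+T_0^{-1/2})\|w\|\big)\|w\|\preceq0$, by Lemma~\ref{L:second}. This proves \eqref{cross}.

Multiply \eqref{ac} by $m$ and integrate. The term at time $T$ is nonnegative, and the one at time $T_0$ is $O(\E)$. By \eqref{errs} and the bounds on $B$,
\[
-\iint(m_t\A+m_x\psi\pi)\preceq C\iint\omega_Rs^2-\iint(m\psi)_xI-\iint(mH)_xJ.
\]
Up to small functions, $(m\psi)_x=m\psi_x$, $I=\mu\psi_x/v$, $(mH)_x=\alpha m\pi_x/\bar p$, and $J=\frac\kappa R(\bar ps_x+\alpha\pi_x)$ by \eqref{J}. The squares have the favorable sign, and $\iint m\pi_xs_x\approx0$ by \eqref{cross}. This gives \eqref{balA}.

In the same way, multiplying \eqref{s} by $m\bar zs$ gives
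\[
-\frac12\iint m_t\bar z^2s^2+\alpha\iint(p^{-\alpha}m\bar zs)_xJ\preceq0.
\]
Since $|\bar p_x|\le C\rho$ on $\Omega$, we have $(p^{-\alpha}m\bar zs)_x=\bar p^{-\alpha}(m\bar zs)_x$ up to a small function. Now \eqref{J} and \eqref{cross} give \eqref{balS}.
\end{proof}

\section{Estimates near a shock}\label{S5}

We treat a $3$-shock, drop the index, and regard $w$ as a function of $(t,\xi)$. By Taylor's formula and the description of $\bar U$ in the zones \eqref{zones},
\begin{equation}\label{near}
w_t=\LL w+\dot XS'+g,
\end{equation}
where on each fixed interval $|\xi|\le L$, up to terms with a factor $e^{-ct}$,
\[
|g|\le C\Big(|\dot X||w_\xi|+(|w|+|w_\xi|)\big(|w|+|(\psi,\vt)_\xi|\big)+|w||(\psi,\vt)_{\xi\xi}|\Big).
\]
Thus $\iint_{|\xi|\le L}|g|^2\le C_L(\M^2+e^{-cT_0})$. By \eqref{shift}, equation \eqref{near} becomes
\[
w_t=\LL_0w+g,\qquad \LL_0w:=\LL w-\langle\ell,w\rangle S',\qquad\langle\ell,w\rangle:=\int\ell\cdot w\,d\xi.
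\]

\subsection{Stationary solutions}
Put
\[
\|y\|_1^2=\|y'\|^2+\|\jp\xi^{-1}y\|^2,\qquad \|y\|_0=\|\jp\xi^{-2}y\|,\qquad \K=\{b:\ \|b\|_1<\infty,\ \LL_0b=0\}.
\]
For a vector $(\phi,\psi,\vt)\in\R^3$, the linearized flux of acoustic energy into the shock from the downstream side is
\[
\mathcal F(\phi,\psi,\vt)=\psi\pi^*-\frac\sigma2\Big(\psi^2+\frac{(\pi^*)^2}{\cs(U^*)^2}\Big),\qquad \pi^*=\frac{R\vt-p^*\phi}{v^*}.
\]

\begin{lemma}\label{L:stat}
The space $\K$ is finite-dimensional. Each $b\in\K$ has limits $b^{\rm up}$ at $+\infty$ and $b^{\rm down}$ at $-\infty$, attained with an error $O(e^{-c|\xi|}\|b\|_0)$, and
\begin{equation}\label{absorb}
c\|b\|_0^2\le\mathcal F(b^{\rm down})+C|b^{\rm up}|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $b=(\phi,\psi,\vt)\in\K$ and $\beta=-\langle\ell,b\rangle$, so that $\LL b+\beta S'=0$. In normalized variables, \eqref{lin} and \eqref{lin3} show that
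\[
\phi+\psi+\beta V,\qquad \psi+\tau-\beta V,\qquad \vt-\Gamma\psi+j-\Gamma V\tau+\beta\big(\Theta+\tfrac\Gamma2V^2\big)
\]
are constant. Hence $(\phi,\vt)$ solves the linearization of the planar system \eqref{prof}, with a source which converges exponentially and depends linearly on $\beta$ and the three constants. So $\dim\K\le6$. Both end states are hyperbolic and $|b|\le C\jp\xi^{1/2}\|b\|_1$. Therefore $b$ converges exponentially, and its limits satisfy the linearized Rankine--Hugoniot conditions, with $\beta$ as the variation of the speed.

If both limits vanish, then $\beta$ and the three constants vanish. Since the downstream state is a saddle, $b$ is a multiple of $S'$, and $\langle\ell,b\rangle=0$ gives $b=0$.

Now let $b\ne0$ and $b^{\rm up}=0$, and return to the original variables. As $\sigma$ is not a characteristic speed at $U^*$, the nonzero vector $b^{\rm down}$ is tangent at $U^*$ to the Hugoniot curve of $U_+$. This curve is parametrized by $p$, and on it
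\[
\sigma^2=\frac{(\gamma+1)p+(\gamma-1)p_+}{2v_+}=\frac{(\gamma-1)p+(\gamma+1)p_+}{2v},\qquad u-u_+=\frac{p-p_+}\sigma .
\]
So for $b^{\rm down}$ we have $\pi^*\ne0$ and $\sigma\psi=(1-d)\pi^*$, where
\[
0<d=\frac{(\gamma+1)(p^*-p_+)}{2((\gamma+1)p^*+(\gamma-1)p_+)}<\frac{(\gamma+1)(p^*-p_+)}{2\gamma p^*}=1-\frac{\sigma^2}{\cs(U^*)^2}.
\]
Consequently
\[
\mathcal F(b^{\rm down})=\frac{(\pi^*)^2}{2\sigma}\Big(1-\frac{\sigma^2}{\cs(U^*)^2}-d^2\Big)>0.
\]
The quadratic form $b\mapsto\mathcal F(b^{\rm down})$ is thus positive definite on the kernel of $b\mapsto b^{\rm up}$. In finite dimension this implies \eqref{absorb}.
\end{proof}

\subsection{The perturbation is almost stationary}
Let $\mathbb P$ be the projection onto $\K$ which is orthogonal for $\|\cdot\|_0$.

\begin{lemma}\label{L:quasi}
$\int_{T_0}^T\|w-\mathbb Pw\|_0^2\,dt=\RR$.
\end{lemma}

\begin{proof}
\noindent$\bullet$ {\bf A stationary estimate.} For every $\epsilon>0$ there is $K_\epsilon$ such that
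\begin{equation}\label{compact}
\|y-\mathbb Py\|_0^2\le\epsilon\|y\|_1^2+K_\epsilon\|\jp\xi^{-1}\LL_0y\|^2 .
\end{equation}
Otherwise there are $y_n$ with $\|y_n-\mathbb Py_n\|_0=1$, $\|y_n\|_1$ bounded and $\jp\xi^{-1}\LL_0y_n\to0$ in $L^2$. A subsequence converges weakly for $\|\cdot\|_1$ and strongly for $\|\cdot\|_0$. Its limit lies in $\K$, which is a contradiction.

\noindent$\bullet$ {\bf Localization.} For a small $\delta'>0$ let
\[
y=\min\{1,t-T_0\}\,\big(1-\chi_{\delta'}(|\xi|)\big)\,w,\qquad f=y_t-\LL_0y.
\]
Then $y(T_0)=0$. By \eqref{chi}, the commutator of $\LL_0$ with the cutoff is $O(\delta'\jp\xi^{-1}(|w|+|w_\xi|))$. Use \eqref{Hardy}, the bound on $g$, and the second part of Lemma~\ref{L:basic}. For each fixed $\delta'$ we find
\begin{equation}\label{yf}
\int_{T_0}^T\|y\|_1^2\,dt\le C\M,\qquad \int_{T_0}^T\big(\|f\|^2+\|w-y\|_0^2\big)dt\le C(\delta')^2\M+\RR .
\end{equation}

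\noindent$\bullet$ {\bf Filtering in time.} By the Paley--Wiener theorem, a bounded holomorphic operator-valued function on $\re\lambda>0$ defines, through the Laplace transform in $t-T_0$, a causal operator on Hilbert space valued $L^2(T_0,\infty)$. It therefore acts on $L^2(T_0,T)$, with norm at most the supremum of the symbol.

For $0<h<1$ let $\T$ have the symbol $\widehat\T(\lambda)=(\lambda/(\lambda+h))^k$, with $k$ from Lemma~\ref{L:res}. Then $|\widehat\T|\le1$ and $|\lambda(1-\widehat\T)|\le kh$. Since $\LL S'=0$ and $\langle\ell,S'\rangle=1$,
\[
(\lambda-\LL_0)^{-1}f=(\lambda-\LL)^{-1}f-\frac{\langle\ell,(\lambda-\LL)^{-1}f\rangle}{\lambda+1}S'.
\]
By Lemma~\ref{L:res}, $\widehat\T(\lambda)(\lambda-\LL_0)^{-1}$ is bounded on $\re\lambda>0$. Extend $y$ beyond $T$ by reflection and a cutoff, and define $f=y_t-\LL_0y$ there too. Then $\hat y=(\lambda-\LL_0)^{-1}\hat f$, and causality gives
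\[
\int_{T_0}^T\|\T y\|^2dt\le C_h\int_{T_0}^T\|f\|^2dt .
\]
The remaining part $y^\flat=y-\T y$ satisfies $\LL_0y^\flat=\partial_t(1-\T)y-(1-\T)f$. As $\T$ acts only in time,
\[
\int_{T_0}^T\|y^\flat\|_1^2\,dt\le C\M,\qquad \int_{T_0}^T\|\jp\xi^{-1}\LL_0y^\flat\|^2dt\le Ch^2\M+C\int_{T_0}^T\|f\|^2dt .
\]
Apply \eqref{compact} to $y^\flat$ and use \eqref{yf}:
\[
\int_{T_0}^T\|w-\mathbb Pw\|_0^2\,dt\le C(\epsilon+K_\epsilon h^2)\M+C(1+K_\epsilon+C_h)\big((\delta')^2\M+\RR\big).
\]
The lemma follows by choosing $\epsilon$, $h$ and $\delta'$ in this order.
\end{proof}

\subsection{Necessity of spectral stability}\label{s:nec}
Assume the conclusion of Theorem~\ref{T1}, and suppose that $\LL b=\lambda b$ with $b\ne0$, $\re\lambda\ge0$ and $\lambda\ne0$. Take $T_0=\epsilon^{-4}$ and $w(T_0)=\epsilon\re b$, centered at the shock. Regard $w/\epsilon$ and $\dot X/\epsilon$ as functions of $t'=t-T_0$ and $\xi$. They are bounded in the norms of \eqref{main}, and in \eqref{near} we have $g/\epsilon\to0$ in $L^2_{\rm loc}$ as $\epsilon\to0$. Pass to a weak limit, do the same for $\operatorname{Im}b$, and combine the two limits. We obtain $y\in L^\infty(0,\infty;H^1)$ and $\beta\in L^2(0,\infty)$ with
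\[
y_{t'}=\LL y+\beta S',\qquad y(0)=b,\qquad y_\xi,\ (y_2,y_3)_{\xi\xi}\in L^2((0,\infty)\times\R).
\]
By \eqref{lin}, $\re\int\LL y\cdot\bar y\le C\|y\|^2$, so this linear problem has only one solution. Hence $y=e^{\lambda t'}b+(\int_0^{t'}\beta)S'$. But then $\|y_\xi\|\ge\operatorname{dist}(b',\mathbb CS'')>0$ for all $t'$, a contradiction.

\section{Proof of Proposition \ref{P:main}}\label{S6}

We apply Lemma~\ref{L:bal} to four weights. Each is admissible, and vanishes outside $\Omega$ when $T_0$ is large in terms of $\delta$.

For each shock let $b_i(t)=\mathbb Pw(t)$ be the projection from Section~\ref{S5}, and let $\mathcal B=\sum_i\int_{T_0}^T\|b_i\|_0^2\,dt$. By \eqref{Hardy} and Lemma~\ref{L:quasi},
\begin{equation}\label{GS}
\mathcal B\le C\M,\qquad \G^S\le C\mathcal B+\RR .
\end{equation}
The function $\chi_\delta'$ has compact support and integral one. So Lemmas~\ref{L:stat} and \ref{L:quasi} give, for a $3$-shock and any fixed quadratic form $F$,
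\begin{equation}\label{trace}
\iint\chi_\delta'(\xi_3)F(w)\approx\int_{T_0}^TF(b_3^{\rm up})\,dt,\qquad \iint\chi_\delta'(-\xi_3)F(w)\approx\int_{T_0}^TF(b_3^{\rm down})\,dt .
\end{equation}
On these two supports $\bar U$ is within $C\delta$ of $U_+$ and of $U^*$ respectively. Thus, by \eqref{Xdot} and \eqref{Aquad}, in such integrals we may drop $\dot X_3$ and replace $\A$ and $\psi\pi$ by their quadratic parts at these states. The same holds for a $1$-shock after reflection.

\medskip\noindent$\bullet$ {\bf The rarefactions.} For a $1$-rarefaction take $m=m_0(x/t)$, where $m_0=0$ on $[-4c_1,\infty)$, and $m_0'\le0$ has compact support and is negative on a neighborhood of the speeds of the fan. Then $-m_t\ge c\,\omega_R-Ce^{-ct}$ for $x\le0$. On the support of $m$, the function $\omega_C$ is exponentially small in $t$, so $(m\bar zs)_x=m\bar zs_x$ up to a small function. A $3$-rarefaction is symmetric. Hence \eqref{balS} gives
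\[
\iint\omega_Rs^2\preceq0,
\]
and the right side of \eqref{balA} may be replaced by $0$.

\medskip\noindent$\bullet$ {\bf Upstream of a shock.} Take $m=\chi_\delta(\xi_3)$. Again $(m\bar zs)_x=m\bar zs_x$ up to a small function. Adding \eqref{balA} and \eqref{balS},
\[
\iint\chi_\delta'(\xi_3)\Big[(\sigma_3+\dot X_3)\big(\A+\tfrac12\bar z^2s^2\big)-\psi\pi\Big]\preceq0 .
\]
Since $\sigma_3>\cs(U_+)$, the bracket is at least $c|w|^2$. By \eqref{trace} and symmetry,
\begin{equation}\label{up}
\sum_i\int_{T_0}^T|b_i^{\rm up}|^2dt\preceq0 .
\end{equation}

\medskip\noindent$\bullet$ {\bf The acoustic energy downstream.} Let $m^\flat=\chi_\delta(\xi_1)\chi_\delta(-\xi_3)$, where a factor is omitted if the corresponding wave is not a shock. Near a $3$-shock,
\[
-(m^\flat_t\A+m^\flat_x\psi\pi)=\chi_\delta'(-\xi_3)\big(\psi\pi-(\sigma_3+\dot X_3)\A\big).
\]
So \eqref{balA} and \eqref{trace} give $\sum_i\int_{T_0}^T\mathcal F_i(b_i^{\rm down})\,dt\preceq0$, where $\mathcal F_i$ is the form $\mathcal F$ of the $i$-shock. With \eqref{absorb}, \eqref{up} and \eqref{GS} we conclude that
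\begin{equation}\label{B0}
\mathcal B\preceq0,\qquad \G^S\preceq0 .
\end{equation}

\medskip\noindent$\bullet$ {\bf The contact wave.} Assume that it is present. Take $m=m^\flat/N$, with $N$ from Lemma~\ref{L:N}, and put $f=\bar zs/N$ and $n=N/Z$. Because $z$ is constant on rarefactions, $\bar z-Z$ and its $x$-derivative are $O(\rho)$ on the support of $m^\flat$. Up to small functions we therefore have there
\[
(m\bar zs)_x=m^\flat f_x,\qquad s_x=(nf)_x .
\]
Moreover $(a(\bar p)-a_*)n_x$ and $m^\flat_xn_x$ are $O(e^{-ct})$. After an integration by parts, \eqref{balS} becomes
\[
\iint m^\flat\Big(a(\bar p)\,nf_x^2+\frac12(N_t-a_*n_{xx})f^2\Big)\preceq\frac12\iint m_t^\flat Nf^2\preceq C\mathcal B\preceq0,
\]
where we used \eqref{trace} and \eqref{B0}. By Lemma~\ref{L:N}, $N_t-a_*n_{xx}=|Z'|/(2t)$. Apply \eqref{Hardy} to $m^\flat f$ in the variable $x/\sqrt t$, with $g=|Z'|$. This gives $\iint\omega_C(m^\flat f)^2\preceq0$. Since $\omega_C=O(e^{-ct})$ where $m^\flat\ne1$, Lemma~\ref{L:mor} yields
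\[
\G^C\preceq0 .
\]

\medskip\noindent$\bullet$ {\bf Conclusion.} Lemma~\ref{L:basic} now gives $\M\le C\delta^{1/2}\M+\RR$, with $C$ independent of $\delta$. Fix $\delta$ so small that $C\delta^{1/2}\le1/4$, and then take $\epsilon=1/4$ in the definition of $\RR$. This proves Proposition~\ref{P:main}, and with it Theorem~\ref{T2}. \qed

\section{Proof of Theorem \ref{T3}}\label{S7}

We work in the normalized variables of Section~\ref{s:shock}. All other notation is local to this section and Appendix~\ref{AppC}, and a bar now denotes complex conjugation.

\subsection{Estimates on the profile}
By \eqref{prof} and $\Theta_0>0$, the functions
\[
s=\frac{V'}{V\Pi}=1-\frac{\Theta}{V\Pi},\qquad x=\frac q\Theta,\qquad y=\frac q{\Gamma\Pi^2+q}
\]
take values in $(0,1)$.

\begin{lemma}\label{L:prof}
If $\nu\le2\gamma-1$, then
\begin{equation}\label{constr}
x\le2\nu,\qquad y\le2\nu,\qquad 2x(1-s)\ge(\nu-1)s .
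\end{equation}
\end{lemma}

\begin{proof}
Let $x_0=q/(\Theta-\Theta_0)=q/(q+\Gamma\Pi^2/2)$, so that $\max\{x,y\}\le x_0<1$. By \eqref{prof} and \eqref{prof2},
\[
x_0'=V(1-x_0)(2s-x_0/\nu).
\]
Since $x_0(-\infty)=0$, we get $x_0\le2\nu$.

For the last inequality we may assume $\nu>1$. The positive function $\varrho=q/V'=x(1-s)/s$ satisfies
\[
\varrho'=\Pi(\Gamma-\varrho)+\frac V\nu\varrho(\nu-1-\varrho).
\]
If $\varrho(\xi_0)<\min\{\Gamma,\nu-1\}$, then $\varrho'$ is bounded below by a positive constant on $(-\infty,\xi_0]$, which contradicts $\varrho>0$. Hence $\varrho\ge\min\{\Gamma,\nu-1\}\ge(\nu-1)/2$.
\end{proof}

\subsection{Change of unknowns}
Let $(\phi,\psi,\vt)$ be in the kernel of $\lambda-\LL$, with $\re\lambda\ge0$ and $\lambda\ne0$. By Lemma~\ref{L:res}, \eqref{lin} and \eqref{lin3}, the functions $\phi$, $\psi$ and $\vt-\Gamma V\psi$ have integral zero. So they have exponentially decaying antiderivatives $\Phi$, $\Psi$ and $E$. Put
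\[
\Xi=\Psi/\Pi,\qquad P=\Xi',\qquad \omega=E+\Gamma V\Psi .
\]
Integrating \eqref{lin} and \eqref{lin3} gives
\begin{equation}\label{int}
D\Phi=\Psi',\qquad VD\Psi=\Psi''+\Pi\Phi'-\vt,\qquad D\omega=j-\Gamma\Pi^2P,\qquad \omega'=\vt+\Gamma\Pi V'\Xi .
\end{equation}
We now subtract a local translation of the profile by $\Xi$:
\[
Z=\vt-\Theta'\Xi,\qquad Y=\phi-V'\Xi-\lambda V\Xi,\qquad W=\omega-q\Xi .
\]
By \eqref{prof} and \eqref{prof2}, the last three equations in \eqref{int} become
\[
\Pi Y=Z-V\Pi P-\frac{(\Pi^2P)'}\Pi,\qquad DW=\frac{\nu Z'+qY}V-\Gamma\Pi^2P,\qquad W'=Z-qP.
\]
Eliminating $Y$, we obtain a system in which only $W$, $Z$ and $P$ appear:
\begin{equation}\label{thermal}
W'=Z-qP,\qquad \lambda VW=\nu Z'+\Big(V+\frac q\Pi\Big)Z-V(\Gamma\Pi^2+2q)P-\frac q{\Pi^2}(\Pi^2P)'.
\end{equation}

\subsection{The energy identity}
Multiply the first two equations of \eqref{int} by $\bar\Phi$ and $\bar\Xi$, add, and integrate. Since $(V/\Pi)'=V'/\Pi^2$, the real part is
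\[
\re\lambda\int\big(|\Phi|^2+V\Pi|\Xi|^2\big)+\int\Big(\Pi|P|^2+\frac{V'+V''}2|\Xi|^2\Big)+\re\int\vt\,\bar\Xi=0 .
\]
Insert $\vt=W'+q\Xi'+\Theta'\Xi$ and integrate by parts. By \eqref{prof2}, the coefficient of $|\Xi|^2$ becomes $\frac12(V'+V''-q')+\Theta'=\frac{3-\gamma}2\Pi V'$. Thus
\begin{equation}\label{mech}
\re\lambda\int\big(|\Phi|^2+V\Pi|\Xi|^2\big)+\int\Big(\Pi|P|^2+\frac{3-\gamma}2\Pi V'|\Xi|^2-\re(W\bar P)\Big)=0 .
\end{equation}
Next, multiply the second equation of \eqref{thermal} by $n\bar W$, where
\[
n=\frac{\Pi}{\Theta(\Gamma\Pi^2+q)}.
\]
Integrate the terms with $Z'$ and $(\Pi^2P)'$ by parts, and take the real part. Add \eqref{mech} and the identity $\frac12\int(Vn|W|^2)'=0$, and replace $W'$ by $Z-qP$ everywhere. The result is
\begin{equation}\label{total}
\re\lambda\int\big(|\Phi|^2+V\Pi|\Xi|^2+Vn|W|^2\big)+\frac{3-\gamma}2\int\Pi V'|\Xi|^2+\int\mathcal Q=0,
\end{equation}
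where
\begin{gather*}
\mathcal Q=\Pi|P|^2+n\re\big[(\nu Z-qP)\overline{(Z-qP)}\big]+A\re(W\bar Z)+B\re(W\bar P)+\tfrac12(Vn)'|W|^2,\\
A=\nu n'-\frac{nq}\Pi,\qquad B=Vn(\Gamma\Pi^2+q)-1-\Pi^2\Big(\frac{qn}{\Pi^2}\Big)'.
\end{gather*}
Set
\begin{equation}\label{eac}
e=1-\nu s,\qquad a=xs+ye,\qquad c=x+ye .
\end{equation}
By \eqref{prof} and \eqref{prof2}, the logarithmic derivatives of $\Pi$, $\Theta$ and $\Gamma\Pi^2+q$ are $-sV$, $-xV/\nu$ and $-(1-y)sV-yV/\nu$. Also $q/\Pi=x(1-s)V$. Hence
\[
\frac{n'}n=\frac{Vc}\nu,\qquad \frac An=Va,\qquad \frac Bn=q\Big(\frac V\nu-\frac{V'}\Pi-\frac{n'}n\Big)=\frac{qV}\nu(e-c),\qquad \frac\Pi n=\frac{q^2}{xy}.
\]
Therefore $\mathcal Q/n=\frac12V'|W|^2+F(qP,Z,VW)$, where $F$ is the Hermitian extension of the real quadratic form
\begin{equation}\label{F}
F(\zeta)=\Big(1+\frac1{xy}\Big)\zeta_1^2-(\nu+1)\zeta_1\zeta_2+\nu\zeta_2^2+a\zeta_2\zeta_3+\frac{e-c}\nu\zeta_1\zeta_3+\frac c{2\nu}\zeta_3^2 .
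\end{equation}

\begin{lemma}\label{L:alg}
If $0<\nu\le3$ and $x,y,s\in(0,1)$ satisfy \eqref{constr}, then the form defined by \eqref{eac} and \eqref{F} is positive definite.
\end{lemma}

This is proved in Appendix~\ref{AppC}. Under \eqref{range}, Lemmas~\ref{L:prof} and \ref{L:alg} show that all three terms in \eqref{total} are nonnegative, and that $P=Z=W=0$. Since $\Xi$ decays, $\Xi=0$. Then $\psi=\vt=0$, and the second equation of \eqref{int} gives $\phi=0$. So $\lambda$ is not an eigenvalue. This proves Theorem~\ref{T3}, and hence Theorem~\ref{T1}. \qed

\appendix

\section{Relative entropy and acoustic energy}\label{AppA}

The ansatz satisfies
\begin{equation}\label{bart}
\bar p_t=-\frac{\gamma\bar p}{\bar v}\bar u_x+\frac{\gamma-1}{\bar v}\bar\HH+O(|r|),\qquad c_v\bar\theta_t=-\bar p\bar u_x+\bar\HH+O(|r|).
\end{equation}
By \eqref{pert}, $\psi\psi_t-\pi u_x=-(\psi\pi)_x-\pi\bar u_x+\psi I_x+\psi r_2$. Also $\HH=\bar\HH+J_x+J_0$.

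Let $\Delta=\ln(p/\bar p)+\gamma\ln(v/\bar v)=\ln(\theta/\bar\theta)+(\gamma-1)\ln(v/\bar v)$. Then $\eta=\frac12\psi^2+c_v\vt+\bar p\phi-c_v\bar\theta\Delta$, and \eqref{NS} gives
\[
\eta_t=\psi\psi_t-\pi u_x+\frac\vt\theta\HH+\bar p_t\phi-c_v\bar\theta_t\Delta .
\]
Insert \eqref{bart}. The coefficient of $\bar u_x$ is $-\pi-\gamma\bar p\phi/\bar v+\bar p\Delta=-\bar p[\Phi(p/\bar p)+\gamma\Phi(v/\bar v)]$. The coefficient of $\bar\HH$ is $\vt/\theta+(\gamma-1)\phi/\bar v-\Delta=O(|w|^2)$. This is \eqref{eta}.

Next, $\A=\frac12\psi^2+zG$ with $G=\frac{p^\alpha}{\gamma-1}+\bar pp^{-1/\gamma}-\frac{\bar p^\alpha}\alpha$. We have $G=0$ at $p=\bar p$ and $\partial_pG=\gamma^{-1}p^{-1-1/\gamma}\pi$, which gives \eqref{Aquad}. From \eqref{NS} and $z_t=\alpha p^{-\alpha}\HH$,
\[
\A_t=\psi\psi_t-\pi u_x+H\HH+\bar p_tv\big(1-(p/\bar p)^{1/\gamma}\big).
\]
Insert \eqref{bart}. The coefficient of $\bar\HH$ is $H+(\gamma-1)\frac v{\bar v}(1-(p/\bar p)^{1/\gamma})=O(|\pi||w|)$. Since $v/\bar v=(1+s)(\bar p/p)^{1/\gamma}$, the coefficient of $\bar u_x$ is
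\[
B=-\pi+\gamma\bar p(1+s)\big(1-(\bar p/p)^{1/\gamma}\big)=\pi s-\frac{\gamma+1}{2\gamma\bar p}\pi^2+O(\pi^2|w|).
\]
This proves \eqref{ac} and the bounds on $B$.

\section{Proof of Lemma \ref{L:res}}\label{AppB}

Throughout, $\re\lambda\ge0$ and $\lambda\ne0$. For $Y=(\phi,\psi,\psi',\vt,\vt')$, the system \eqref{lin} has the form $Y'=\mathbb A(\xi,\lambda)Y+F$ with $\|F\|\le C\|f\|$. The matrix $\mathbb A$ is affine in $\lambda$ and converges exponentially to limits $\mathbb A_\pm(\lambda)$.

\medskip\noindent$\bullet$ {\bf Invertibility.} Linearize about any constant state $(v,u,\theta)$, keeping the frame speed $1$. If $e^{il\xi}(\phi,\psi,\vt)$ solves the homogeneous system with $l\in\R$, then
\[
\re\lambda\Big(\frac pv|\phi|^2+|\psi|^2+\frac{|\vt|^2}{\Gamma\theta}\Big)+\frac{l^2}v\Big(|\psi|^2+\frac{\nu|\vt|^2}{\Gamma\theta}\Big)=0.
\]
If $l\ne0$, then $\psi=\vt=0$, and the second equation gives $\phi=0$. If $l=0$, the solution vanishes because $\lambda\ne0$. So the corresponding matrix has no imaginary eigenvalue. As the set of states is connected, $\mathbb A_+$ and $\mathbb A_-$ have unstable subspaces of the same dimension. Hence the system has exponential dichotomies on both half-lines, eigenfunctions decay exponentially, and $\lambda-\LL$ is Fredholm of index zero \cite{Pal}. If $S$ is spectrally stable, $\lambda-\LL$ is invertible, and the inverse is locally bounded in $\lambda$.

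\medskip\noindent$\bullet$ {\bf Large $\lambda$.} Let $n=\|(\phi,\psi,\vt)\|+\|f\|$. Testing the second and third equations of \eqref{lin} with $\psi$ and $\vt$ gives
\[
\lambda\|(\psi,\vt)\|^2+\int V^{-1}\big(|\psi'|^2+\nu|\vt'|^2\big)=O\big(n\|(\psi',\vt')\|+n^2\big).
\]
The real part yields $\|(\psi',\vt')\|\le Cn$, and then $\|(\psi,\vt)\|\le Cn|\lambda|^{-1/2}$. The first equation gives $\|\phi\|_{H^{-1}}\le Cn/|\lambda|$. Hence $\|\tau\|_{H^{-1}}\le Cn|\lambda|^{-1/2}$.

Let $G=(1+\partial_\xi)^{-1}$. We have $D\phi+\Pi\phi=V\tau+\vt+f_1$ and $\tau=G\tau+DG\psi-Gf_2$. So $h=\phi-VG\psi$ satisfies
\[
Dh+\Pi h=VG(\tau-f_2)+\vt+f_1+(V'-\Pi V)G\psi .
\]
Since $\Pi\ge c$, testing with $h$ gives $\|h\|\le C(n|\lambda|^{-1/2}+\|f\|)$. Therefore $\|(\phi,\psi,\vt)\|\le C\|f\|$ for large $|\lambda|$.

\medskip\noindent$\bullet$ {\bf Small $\lambda$.} The exponent $k$ may increase from line to line. By the conjugation lemma \cite{MeZ}, there are matrices $\mathbb T_\pm(\xi,\lambda)$ on $\pm\xi\ge0$, holomorphic near $\lambda=0$ and uniformly bounded with their inverses, such that $Y_\pm=\mathbb T_\pm^{-1}Y$ solves
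\[
Y_\pm'=\mathbb A_\pm Y_\pm+\mathbb T_\pm^{-1}F .
\]
The distance from the spectrum of $\mathbb A_\pm(\lambda)$ to $i\R$ is a continuous semialgebraic function on the closed right half of the unit disc, and it vanishes only at $0$. By the \L ojasiewicz inequality it is at least $c|\lambda|^k$. Let $\mathbb P^s_\pm$ and $\mathbb P^u_\pm$ be the stable and unstable projections of $\mathbb A_\pm$. Cauchy's formula gives
\[
|e^{\xi\mathbb A_\pm}\mathbb P_\pm^s|+|e^{-\xi\mathbb A_\pm}\mathbb P_\pm^u|\le C|\lambda|^{-k}e^{-c|\lambda|^k\xi},\qquad \xi\ge0.
\]
By variation of constants, a solution $Y\in L^2$ therefore satisfies
\[
\|Y\|\le C|\lambda|^{-k}\big(|Y(0)|+\|f\|\big),\qquad |\mathbb D(\lambda)Y(0)|\le C|\lambda|^{-k}\|f\|,
\]
where $\mathbb D$ is the $10\times5$ matrix with blocks $\mathbb P^u_+\mathbb T_+(0,\lambda)^{-1}$ and $\mathbb P^s_-\mathbb T_-(0,\lambda)^{-1}$. A nonzero vector in its kernel would give an eigenfunction, so $\mathbb D$ is injective. For small $\lambda$ in the half-disc, the projections are convergent series in a fractional power of $\lambda$, with finitely many negative powers \cite[Chapter II, \S1]{Kato}. The same is then true of the $5\times5$ minors of $\mathbb D$. One of these is not identically zero, so its modulus is at least $c|\lambda|^k$ near $0$. Cramer's rule gives $|Y(0)|\le C|\lambda|^{-k}\|f\|$, which completes the proof. \qed

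\section{Proof of Lemma \ref{L:alg}}\label{AppC}

Completing the square in $\zeta_2$,
\[
4\nu F=\big(2\nu\zeta_2+a\zeta_3-(\nu+1)\zeta_1\big)^2+\frac k{xy}\zeta_1^2+2b\zeta_1\zeta_3+(2c-a^2)\zeta_3^2,
\]
where
\[
k=4\nu-(\nu-1)^2xy,\qquad b=e\big(2+(\nu-1)y\big)-x(e+1-s).
\]
We must show that $k>0$ and $b^2<\Lambda:=k(2c-a^2)/(xy)$. For $1\le\nu\le3$ we have $k\ge4\nu-(\nu-1)^2\ge(\nu+1)^2/2$. If $e\ge0$, then $0\le a\le c$, and so for $k>0$
\begin{equation}\label{Lam}
\Lambda\ge k(2-a)\Big(\frac1y+\frac ex\Big).
\end{equation}

\noindent$\bullet$ {\bf The case $\nu\ge1$, $e\ge0$.} Here $a\le s+e\le1$ and $-1<b\le(\nu+1)e$. By \eqref{Lam},
\[
\Lambda>\tfrac12(\nu+1)^2(1+e)\ge\max\{1,(\nu+1)^2e^2\}\ge b^2 .
\]

\noindent$\bullet$ {\bf The case $e<0$.} Then $\nu>1$. By \eqref{constr} and $x<1$ we have $(\nu+1)s<2$, that is, $e+1-s>0$. Hence
\[
0\le-b\le(\nu+1)(\nu s-1)+2-(\nu+1)s=(\nu-1)\big((\nu+1)s-1\big)<\nu-1 .
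\]
Again by \eqref{constr},
\[
1\ge a\ge xs+e\ge\frac{(3\nu-1)s^2-2(\nu+1)s+2}{2(1-s)}\ge0,
\]
because the numerator has discriminant $4(\nu-1)(\nu-3)\le0$. Since $c=a+x(1-s)$, we get $2c-a^2\ge2x(1-s)$. Therefore
\[
\Lambda\ge(\nu+1)^2(1-s)>\nu^2-1>b^2 .
\]

\noindent$\bullet$ {\bf The case $\nu<1$.} Here $1>e>1-s>0$, which gives $-e\le b\le e(2-x)$. Let $m=\min\{1,2\nu\}$, so that $x,y\le m$. If $\nu\ge1/2$, then $k\ge7/4$. If $\nu\le1/2$, then $k\ge2\nu(2-2\nu(1-\nu)^2)\ge\frac{46}{27}m$. In both cases $k\ge\frac53m$. Using $\nu\ge x/2$,
\[
a\le xs+m(1-\nu s)\le m+x(1-m/2),\qquad\text{so}\qquad 2-a\ge\tfrac12(2-m)(2-x).
\]
The function $m\mapsto(2-m)(1+m/x)$ is concave. On $[x,1]$ it is therefore at least $\min\{2(2-x),1+1/x\}\ge\frac32(2-x)$. By \eqref{Lam},
\[
\Lambda\ge\tfrac56\,e\,(2-x)(2-m)\Big(1+\frac mx\Big)\ge\tfrac54\,e\,(2-x)^2>b^2 .
\]
This completes the proof. \qed

\end{document}
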